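\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cee}{\mathcal{C}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\win}{\mathrm{win}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nin}{\noindent}
\newcommand{\mn}{\medskip\noindent}

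\title{Quantum sorting under partial information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $Q_\eps(P)$, the number of comparisons a quantum algorithm needs in order to identify, with error probability at most $\eps$, an unknown linear extension of a given $n$-element poset $P$. With $e(P)$ the number of linear extensions, we show that
$Q_\eps(P)\ge (1-2\sqrt{\eps(1-\eps)})\ln e(P)/(2\pi)$ for every $P$ and $\eps\le 1/2$, which proves a 2004 conjecture of Yao. The constant $1/(2\pi)$ is best possible: for fixed $\eps\in(0,1)$ we have $Q_\eps(P)\sim \ln e(P)/(2\pi)$ whenever $\ln e(P)=\omega(n)$. In particular, ordinary sorting takes $(1+o(1))\,n\ln n/(2\pi)$ quantum comparisons, half the cost of insertion by optimal quantum ordered search.

The lower bounds rest on the ``windows'' that Aires and Kahn introduced for balancing problems, and on their relation to the centroid of the chain polytope. The upper bound is a mean-field algorithm in which each comparison does full work for both of its elements.
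\end{abstract}

\maketitle

\section{Introduction: sorting theorems}\label{Intro}

In the problem of \emph{sorting under partial information} we are given an $n$-element poset $P$, and must identify an unknown linear extension of $P$ by comparing pairs of elements. We write $E(P)$ for the set of extensions, regarded as order-preserving bijections $f:P\to[n]$, and $e(P)$ for their number. Ordinary sorting is the case of an antichain, \emph{ordered search} is that of a chain plus an isolated element, and merging is that of two unrelated chains.

The classical complexity is governed by the information-theoretic lower bound $\log_2e(P)$. Fredman \cite{Fredman} showed that $\log_2e(P)+2n$ comparisons suffice, and Kahn and Saks \cite{KS} that $O(\ln e(P))$ do; see \cite{KK,CFJJM} for efficient algorithms.

Our subject is the quantum version. Let $Q_\eps(P)$ be the least $T$ such that some quantum algorithm making $T$ comparisons identifies each $f\in E(P)$ with probability at least $1-\eps$. (The model is recalled at the end of this section.) A quantum query can reveal many bits, so counting no longer gives a bound of order $\ln e(P)$. Nonetheless, H{\o}yer, Neerbek and Shi \cite{HNS} proved for the antichain $A_n$ that
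\begin{equation}\label{HNSbd}
Q_\eps(A_n)\ge \Bigl(1-2\sqrt{\eps(1-\eps)}\Bigr)\frac{n(H_n-1)}{2\pi},
\end{equation}
where $H_n=\sum_{k\le n}1/k$, and Yao \cite{Yao} proposed that no poset admits more than a constant factor speedup.

\begin{conj}\label{CYao}
For fixed small $\eps>0$ there is a $c>0$ such that $Q_\eps(P)\ge c\ln e(P)$ for every $P$.
\end{conj}

\nin
Yao proved $Q_\eps(P)\ge c\ln e(P)-c'n$, which gives nothing when $\ln e(P)=o(n)$. Cardinal, Joret and Roland \cite{CJR} proved the conjecture for series-parallel posets and a somewhat larger class. As far as we know these are the best results to date. We prove the conjecture with the constant of \eqref{HNSbd}.

\begin{thm}\label{TYao}
For every $P$ and $\eps\in[0,1/2]$,
\[
Q_\eps(P)\ge \Bigl(1-2\sqrt{\eps(1-\eps)}\Bigr)\frac{\ln e(P)}{2\pi}.
\]
\end{thm}

The correct constant has been unknown even for $A_n$. The upper bounds we know of all insert the elements one at a time by quantum ordered search. Work on that problem (e.g.\ \cite{FGGS,CLP,BH}) recently culminated in an exact algorithm of Carolan and Childs \cite{CC} using $(1/\pi+o(1))\ln n$ comparisons, which matches a lower bound of \cite{HNS}. This gives $Q_0(A_n)\le(1/\pi+o(1))n\ln n$, and leaves a gap of a factor of at least $2$ from \eqref{HNSbd}. Our second theorem says that $1/(2\pi)$ is the right value.

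\begin{thm}\label{Tsharp}
For each $\delta>0$ there are $c,C>0$ such that the following hold for every $P$.

\nin
{\rm (a)} There is a quantum algorithm that never errs and whose (random) number of comparisons $T$ satisfies, on every $f\in E(P)$,
\[
\E\Bigl(T-\frac{\ln e(P)}{2\pi}\Bigr)^+\le \delta\ln e(P)+Cn.
\]

\nin
{\rm (b)} Any quantum algorithm making at most $(\frac1{2\pi}-\delta)\ln e(P)$ comparisons has success probability at most $C^ne(P)^{-c}$ on some $f\in E(P)$.
\end{thm}

\nin
By Markov's Inequality, stopping the algorithm in (a) after $\ln e(P)/(2\pi)+(\delta\ln e(P)+Cn)/\eps$ comparisons causes error at most $\eps$. So we have:

\begin{cor}\label{Casymp}
For fixed $\eps\in(0,1)$, if $\ln e(P)\gg n$ then $Q_\eps(P)\sim\ln e(P)/(2\pi)$. In particular,
\[
Q_\eps(A_n)\sim\frac{n\ln n}{2\pi}\approx 0.110\,n\log_2n.
\]
\end{cor}

\nin
\emph{Remarks.}
1. For $A_n$ both halves of the corollary are improvements: the upper bound by a factor of $2$, and the lower bound by removal of the dependence on $\eps$ in \eqref{HNSbd}. Taking $\eps$ small shows that $1/(2\pi)$ cannot be increased in Theorem~\ref{TYao}.

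\nin
2. Some hypothesis like $\ln e(P)\gg n$ is needed. For ordered search $e(P)=n$, while the lower bound of \cite{HNS} is close to $(\ln n)/\pi$ when $\eps$ is small.

\nin
3. The key to the lower bounds comes from work of Aires and Kahn \cite{AK} on a different problem, that of finding balanced pairs. They measure the freedom of an element by its expected \emph{window}, note that the windows are, up to scale, the coordinates of the centroid of the chain polytope, and use Gr\"unbaum's Theorem at that centroid to show that many extensions force large windows. The quantum adversary of \cite{HNS,Yao,CJR} slides one element at a time within its window, so this is the information it requires.

\bigskip\nin
\textbf{Outline.}
Section~\ref{Parameters} defines two parameters and reduces Theorem~\ref{TYao} to two statements about them, which are proved in Sections~\ref{Geometry} and \ref{Adversary}. Section~\ref{Small} proves Theorem~\ref{Tsharp}(b), again starting from the centroid. The algorithm, which does not use windows, takes up Sections~\ref{Weak}--\ref{Sorting}; its main ingredient is Theorem~\ref{Tscheme}. Section~\ref{Problems} lists a few questions.

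\mn
\textbf{Usage.}
Throughout, $n=|P|$, $x$ and $y$ are elements of $P$, $H_0=0$, and $|\cdot|$ is used for both cardinality and volume. Implied constants are absolute unless we say otherwise, and $a\gg b$ means $a/b\to\infty$.

A comparison is the unitary $|x,y,b,w\rangle\mapsto|x,y,b\oplus \mathbf 1_{\{f(x)<f(y)\}},w\rangle$. After a Hadamard transform on the bit $b$ it takes the following form: there are mutually orthogonal projections $\Pi_{xy}$ ($x\ne y$), not depending on $f$, and a comparison multiplies the range of $\Pi_{xy}$ by $\sgn(f(x)-f(y))$ and fixes the orthogonal complement of these ranges. In particular a controlled comparison costs one comparison. An algorithm alternates comparisons with arbitrary $f$-independent unitaries on a finite-dimensional space, and ends with a projective measurement. We write $\psi_f^t$ for its state on input $f$ after $t$ comparisons. In describing algorithms we also allow coin tosses and intermediate measurements, which can be deferred in the usual way. Only comparisons are counted.

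\section{Parameters}\label{Parameters}

Let $f$ be uniform in $E(P)$. Put
\[
q(x)=\max\{f(y):y<x\},\qquad r(x)=\min\{f(y):y>x\},\qquad d(x)=f(x)-q(x),
\]
an empty max being $0$ and an empty min $n+1$. Our two parameters are
\[
\win(x)=\E[r(x)-q(x)]\qquad\text{and}\qquad \Lambda(P)=\sum_x\E H_{d(x)-1}.
\]
The first is from \cite{AK}, and the second is called $\mathrm{QLB}(P)$ in \cite{CJR}. Theorem~\ref{TYao} follows at once from the next two statements.

\begin{thm}\label{Twin}
For every $P$,
\[
\ln e(P)\le\sum_x\ln\frac{\win(x)}2\le\Lambda(P)\le2\ln e(P).
\]
\end{thm}

\begin{thm}\label{Tadv}
For every $P$ and $\eps\in[0,1/2]$, $\;Q_\eps(P)\ge(1-2\sqrt{\eps(1-\eps)})\,\Lambda(P)/(2\pi)$.
\end{thm}

\nin
Theorem~\ref{Tadv} is in \cite{CJR} with an unspecified constant, following \cite{HNS,Yao}. We repeat the short proof because the constant matters here.

Theorem~\ref{Twin} also settles the conjecture with which \cite{CJR} ends, that $\Lambda(P)$ is always within a constant factor of the graph entropy bound $\mathrm{LB}(P)$ of Kahn and Kim. Since $\ln e(P)\le \mathrm{LB}(P)\le2\ln e(P)$ \cite{KK,CFJJM}, the factor is at most $2$.

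By an \emph{$x$-fiber} we mean the set of all extensions that induce a given order on $P-x$. On an $x$-fiber of size $w$ we have $r(x)-q(x)=w+1$, while $d(x)$ takes each value in $[w]$ once. Hence
\begin{equation}\label{fiber}
\E d(x)=\win(x)/2\qquad\text{and}\qquad \E H_{d(x)-1}=\E H_{w(x)}-1,
\end{equation}
where $w(x)$ is the size of the $x$-fiber containing $f$. (The second identity uses $\sum_{k<w}H_k=w(H_w-1)$.)

\section{Geometry}\label{Geometry}

Here we prove Theorem~\ref{Twin}. The \emph{order polytope} $\Oh(P)$ is the set of order-preserving $v\in[0,1]^P$. It is the union of the simplices $\Delta_f$ ($f\in E(P)$), each of volume $1/n!$, where $\Delta_f$ consists of the points whose coordinates are ordered as in $f$. The \emph{chain polytope} $\cee(P)$ is the set of nonnegative $v\in\R^P$ whose sum over each chain is at most $1$. Stanley \cite{Stanley} showed that the map $F\mapsto z$ given by
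\begin{equation}\label{transfer}
z_x=F(x)-\max_{y<x}F(y)
\end{equation}
(an empty max again being $0$) is a volume-preserving bijection from $\Oh(P)$ to $\cee(P)$. So
\begin{equation}\label{vol}
|\cee(P)|=e(P)/n!.
\end{equation}

Let $F$ be uniform in $\Oh(P)$, so that $z$ is uniform in $\cee(P)$. Given $F\in\Delta_f$, the coordinate $z_x$ is a sum of $d=d(x)$ consecutive spacings of $n$ independent uniform points of $[0,1]$. It therefore has the $\mathrm{Beta}(d,n+1-d)$ distribution, with mean $d/(n+1)$ and mean logarithm $H_{d-1}-H_n$. Writing $c=\E z$ for the centroid of $\cee(P)$, we get
\begin{equation}\label{dictionary}
(n+1)c_x=\win(x)/2\qquad\text{and}\qquad\Lambda(P)=\sum_x(H_n+\E\ln z_x).
\end{equation}
These identities are from \cite{AK} and \cite{CJR} respectively.

We need Gr\"unbaum's Theorem \cite{Grunbaum} with its exact constant.

\begin{thm}\label{TGrun}
If $\K\subseteq\R^n$ is a convex body and $S$ is a closed halfspace containing its centroid, then $|\K\cap S|\ge(n/(n+1))^n|\K|$.
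\end{thm}

\begin{lemma}\label{Lcentroid}
Let $\K\subseteq[0,\infty)^n$ be a convex body, $z$ a uniform point of $\K$, and $c=\E z$. Then

\nin
{\rm (a)} $n!\,|\K|\le\prod_x((n+1)c_x)$;

\nin
{\rm (b)} $\ln((n+1)c_x)\le H_n+\E\ln z_x$ for each $x$.
\end{lemma}

\nin
Part (a) is the upper bound of \cite[Lemma 5.8]{AK}, with the same proof and $(1+1/n)^n$ in place of $e$. Part (b) is a limiting case of an inequality of Berwald \cite{Berwald}. Both are equalities for the simplex $\{v\ge0:\sum v_x\le1\}$, which is the chain polytope of a chain. This is what allows us to avoid a loss of order $n$ like that in Yao's bound.

\begin{proof}
(a) Apply Theorem~\ref{TGrun} with $S=\{v:\sum v_x/c_x\le n\}$, whose intersection with $[0,\infty)^n$ has volume $n^n\prod c_x/n!$.

(b) Let $a=(n+1)c_x$ and let $Y\geq 0$ have tail $U_0(t)=\pr(Y\ge t)=((1-t/a)^+)^n$. Then $\E Y=c_x$ and $\E\ln Y=\ln a-H_n$, so we should show $\E\ln z_x\ge\E\ln Y$.

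Let $U(t)=\pr(z_x\ge t)$. We have $U(0)=1$, and by the Brunn--Minkowski Theorem $U^{1/n}$ is concave on $\{t\ge0:U(t)>0\}$. So if $U(t)>U_0(t)$ then $U\ge U_0$ on $[0,t]$. Since $\int_0^\infty(U-U_0)=0$, either $U=U_0$ or there is a $t_0\in(0,\infty)$ with $U\ge U_0$ on $(0,t_0)$ and $U\le U_0$ on $(t_0,\infty)$. In the latter case
\[
\E\ln z_x-\E\ln Y=\int_0^\infty\frac{U(t)-U_0(t)}t\,dt\ge\frac1{t_0}\int_0^\infty(U-U_0)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Twin}]
In view of \eqref{vol} and \eqref{dictionary}, the first two inequalities are Lemma~\ref{Lcentroid} for $\K=\cee(P)$.

For the third, assume $n\ge2$, and let $\sigma$ be the family of the $\binom n2$ bits recording the order of each pair under the uniform extension $f$. Let $\sigma^x$ be the subfamily of pairs avoiding $x$, and write $\Ent$ for entropy in nats. Each pair appears in $n-2$ of the subfamilies, so Shearer's Lemma \cite{CGFS} gives $\sum_x\Ent(\sigma^x)\ge(n-2)\Ent(\sigma)$. Using \eqref{fiber} and $H_w-1\le\ln w$, we obtain
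\[
\Lambda(P)\le\sum_x\E\ln w(x)=\sum_x\bigl(\Ent(\sigma)-\Ent(\sigma^x)\bigr)\le2\Ent(\sigma)=2\ln e(P).\qedhere
\]
\end{proof}

\section{Adversary}\label{Adversary}

\begin{proof}[Proof of Theorem~\ref{Tadv}]
For $f,g\in E(P)$ let $\Gamma_x(f,g)=1/|f(x)-g(x)|$ if $f$ and $g$ are distinct members of one $x$-fiber, and $\Gamma_x(f,g)=0$ otherwise. Given an algorithm with $T$ comparisons and error at most $\eps$, set
\[
W_t=\sum_x\sum_{f,g}\Gamma_x(f,g)\langle\psi_f^t,\psi_g^t\rangle .
\]
All the $\psi_f^0$ are equal, so $W_0=2e(P)\Lambda(P)$. Unit vectors that can be distinguished with error at most $\eps$ have inner product at most $2\sqrt{\eps(1-\eps)}$ in absolute value \cite{Ambainis}, so $|W_T|\le2\sqrt{\eps(1-\eps)}\,W_0$. It is thus enough to show
\begin{equation}\label{step}
|W_{t+1}-W_t|\le4\pi e(P).
\end{equation}

A comparison changes $\langle\psi_f^t,\psi_g^t\rangle$ by $-2\sum\langle\Pi_{xy}\psi_f^t,\Pi_{xy}\psi_g^t\rangle$, the sum being over the $(x,y)$ that $f$ and $g$ order differently. Fix $(x,y)$, let $\alpha_f=\|\Pi_{xy}\psi_f^t\|$, and let $\sum'$ run over the pairs $(f,g)$ that order $x$ and $y$ differently. Only $\Gamma_x$ and $\Gamma_y$ can be nonzero on such pairs.

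List the members of an $x$-fiber by increasing position of $x$. Those with $x$ before $y$ form an initial segment. If $f$ is the $k$th from the end of this segment and $g$ is the $l$th after it, then $\Gamma_x(f,g)=1/(k+l-1)$. By Hilbert's Inequality \cite[Ch.~IX]{HLP} the matrix $(1/(k+l-1))_{k,l\ge1}$ has norm $\pi$. Applying this in each fiber gives $\sum'\Gamma_x(f,g)\alpha_f\alpha_g\le\pi\sum_f\alpha_f^2$, and the same holds for $\Gamma_y$. Hence
\[
|W_{t+1}-W_t|\le4\pi\sum_f\sum_{(x,y)}\|\Pi_{xy}\psi_f^t\|^2\le4\pi e(P).\qedhere
\]
\end{proof}

\nin
\emph{Remark.} The proof allows one comparison to make the greatest possible progress on $\Gamma_x$ and on $\Gamma_y$ simultaneously. This accounts for the $2$ in $1/(2\pi)$, and Theorem~\ref{Tsharp}(a) shows that it can happen.

\section{Small success probabilities}\label{Small}

Here we prove Theorem~\ref{Tsharp}(b). We replace $W_t$ by a quantity that changes by a bounded \emph{factor} at each step, in the spirit of the multiplicative adversary method \cite{Spalek}. The quantity is a Sobolev norm of the state, regarded as a function on $\Oh(P)$. We use $\hat\vp(p)=\int\vp(v)e^{-2\pi\ii p\cdot v}dv$.

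The next lemma is an instance of the argument of Helson and Szeg\H{o} \cite{HS}.

\begin{lemma}\label{LHS}
Let $0<\gamma<1/2$ and $\kappa=(1+\sin\pi\gamma)/(1-\sin\pi\gamma)$. Let $w(t)=|(t-a)(t-b)|^\gamma$, where $a,b$ lie in the open lower half-plane. Then for $\vp\in L^2(\R)$,
\[
\int w\,|\widehat{\sgn\cdot\vp}|^2\le\kappa\int w\,|\hat\vp|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $\vp$ is smooth with compact support avoiding $0$, since such functions are dense for the norm on the right. (A continuous functional that vanishes on them is a distribution supported at $0$. Its Fourier transform is then a polynomial in $L^2(1/w)$, so is zero, as $2\gamma<1$.) Let $\vp_\pm$ be the parts of $\vp$ on the two half-lines.

The function $h(\zeta)=e^{-\ii\pi\gamma}(\zeta-a)^\gamma(\zeta-b)^\gamma$ is analytic on the closed upper half-plane, and on $\R$ it satisfies $|h|=w$ and $|\arg h|\le\pi\gamma$. The latter two facts give $|w-h\cos\pi\gamma|\le w\sin\pi\gamma$. Both $\hat\vp_-$ and $\overline{\hat\vp_+}$ extend analytically to the upper half-plane with rapid decay, so $\int h\hat\vp_-\overline{\hat\vp_+}=0$ by Cauchy's Theorem. Therefore, with $S=\int w(|\hat\vp_+|^2+|\hat\vp_-|^2)$,
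\[
2\Bigl|\int w\hat\vp_-\overline{\hat\vp_+}\Bigr|\le2\sin\pi\gamma\int w|\hat\vp_-\hat\vp_+|\le S\sin\pi\gamma .
\]
So both of $\int w|\hat\vp_+\pm\hat\vp_-|^2$ lie between $(1-\sin\pi\gamma)S$ and $(1+\sin\pi\gamma)S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsharp}(b)]
We may assume $\eta:=2\pi\delta/3<1/3$. The algorithm makes $T\le(1-3\eta)\ln e(P)/(2\pi)$ comparisons. Since $\ln\kappa\sim2\pi\gamma$ as $\gamma\to0$, we can fix $\gamma=\gamma(\eta)\in(0,1/2)$ with $\ln\kappa\le2\pi\gamma(1+\eta)$, and then
\begin{equation}\label{kappaT}
\kappa^T\le e(P)^{\gamma(1-2\eta)}.
\end{equation}

Let $F_0\in\Oh(P)$ be the preimage under \eqref{transfer} of the centroid $(c_x)$ of $\cee(P)$. The box $I=\prod_x[F_0(x)-c_x,F_0(x)]$ is contained in $\Oh(P)$, because $y<x$ implies $F_0(y)\le F_0(x)-c_x$. Define vector-valued functions $\Psi_t$ on $\R^P$, of $L^2$-norm $1$, by $\Psi_t=|I|^{-1/2}\psi_f^t$ on $I\cap\Delta_f$ and $\Psi_t=0$ off $I$. Set
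\[
\omega(p)=\prod_x(1+c_x^2p_x^2)^{1/2},\qquad N_t=\int\omega^\gamma\|\hat\Psi_t\|^2 .
\]
Since $\Psi_0$ is constant on $I$, we have $N_0=C_1^n$, where $C_1=\int(1+t^2)^{\gamma/2}(\frac{\sin\pi t}{\pi t})^2dt<\infty$.

We claim $N_{t+1}\le\kappa N_t$. Input-independent unitaries do not affect $N_t$, and a comparison multiplies each of the orthogonal components $\Pi_{xy}\Psi_t(v)$ by $\sgn(v_x-v_y)$. For this component use the coordinates $v_x-v_y$ and $(v_{x'}:x'\ne x)$. Varying the frequency dual to the first of these, with the others fixed, moves $p$ along a line on which $p_x+p_y$ and all the remaining coordinates are constant. On such a line $\omega^\gamma$ is a constant multiple of a weight $w$ as in Lemma~\ref{LHS}. The claim follows on applying the lemma on each line, to each coordinate of the vector, and integrating.

Now let $R=e(P)^{1-\eta}$ and $D=\{p:\omega(p)\le R\}$, and write $\Psi_T=\Psi'+\Psi''$ with $\hat\Psi'=\mathbf 1_D\hat\Psi_T$. By \eqref{kappaT},
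\begin{equation}\label{high}
\|\Psi''\|_2^2\le R^{-\gamma}N_T\le C_1^ne(P)^{-\gamma\eta}.
\end{equation}
Lemma~\ref{Lcentroid}(a) gives $n!\prod c_x\ge e(P)\,n!/(n+1)^n\ge e^{-n}e(P)$. So, with $C_2=e\int(1+t^2)^{-(1+\eta)/2}dt$,
\begin{equation}\label{low}
\frac{|D|}{n!}\le\frac{R^{1+\eta}}{n!}\int\omega^{-1-\eta}\le C_2^ne(P)^{-\eta^2}.
\end{equation}
Let $M_f$ be the projection corresponding to output $f$. By Fourier inversion and Cauchy--Schwarz, $\|M_f\Psi'(v)\|^2\le|D|\,\|M_f\Psi_T\|_2^2$ for all $v$, whence $\sum_f\int_{\Delta_f}\|M_f\Psi'\|^2\le|D|/n!$. The success probability on the extension determined by a uniform point of $I$ is therefore
\[
\sum_f\int_{\Delta_f}\|M_f\Psi_T\|^2\le2|D|/n!+2\|\Psi''\|_2^2,
\]
and \eqref{high} and \eqref{low} complete the proof.
\end{proof}

\section{Weak comparisons}\label{Weak}

We turn to the algorithm. It is convenient to work first in a more generous model, in which the elements have values $X_i\in[0,1]$ and we pay for a query only to the extent that it is made. A \emph{scheme} is a fixed finite sequence of input-independent operations and \emph{optional queries}. An optional query is controlled by a qubit. When the control is $1$ it performs either a comparison or a \emph{threshold query} ``$X_i<a$?'', with $a$ in a finite set fixed in advance. Its \emph{charge} is the probability that the control would be found to be $1$ if it were measured, and the charge of a scheme is the sum of the charges of its queries. (This is the Las Vegas complexity of Belovs and Yolcu \cite{BY}.) We return to the standard model in Section~\ref{Sorting}.

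\begin{thm}\label{Tscheme}
For each integer $m\ge2$ there are an $L$ and a scheme on $L$ elements with the following property. If $X_1,\ldots,X_L$ are independent and uniform in $[0,1]$, then the expected charge is at most
\[
L\Bigl(\frac{\ln m}{2\pi}+O(1)\Bigr),
\]
and the scheme outputs $Y_1,\ldots,Y_L\in[0,1]$ with $\E\ln(1+m|X_i-Y_i|)=O(1)$ for each $i$.
\end{thm}

\nin
This is proved in Section~\ref{Mean}. Its basic step is the following lemma, a variant of the way a ``catalyst'' is reused in \cite{BY}. Let $J$ be the map $(\alpha,\beta)\mapsto(-\beta,\alpha)$ on $\CC^2$. Errors in density matrices are measured in trace norm.

\begin{lemma}\label{Lweak}
Let $\mathcal V$ be a finite-dimensional Hilbert space, $B:\mathcal V\to\CC^2$ a linear map, $G=B^*JB$, $K\ge2$ an integer, and $0<h<1$. Let $s=\pm1$ be the unknown outcome of a given comparison. There is a scheme that acts on states $\rho$ of $\mathcal V$ by
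\[
\rho\mapsto\rho+hs[G,\rho]+O(h^{3/2})
\]
and has charge $\frac K{K-1}h\tr(B^*B\rho)+O(h^{3/2})$. The implied constants depend only on $K$ and an upper bound for $\|B\|$.
\end{lemma}

\begin{proof}
We work in $\mathcal V\oplus\CC^2$, extending $B$ by zero on $\CC^2$. One optional comparison lets us apply the unitary $Z=-sJ$ to the second summand while fixing the first, and its charge is the squared norm of the second component. Note that $Z^2=-1$ and $Z^*=-Z$. Define $\eta>0$ by $h=(K-1)\eta^2/2$, and let
\[
(t_1,\ldots,t_{K+2})=(\tfrac12,\tfrac12,1,\ldots,1,\tfrac12,\tfrac12).
\]
Apply the unitaries $\exp(\eta t_k(B-B^*))$ for $k=1,\ldots,K+2$, with an application of $Z$ between each two consecutive ones.

Suppose we start from $(\Psi,0)$ with $\|\Psi\|=1$. The first component stays $\Psi+O(\eta^2)$. So just before the $k$th unitary the second component is $\eta w_kB\Psi+O(\eta^3)$, where $w_1=0$ and $w_{k+1}=Z(w_k+t_k)$; that is,
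\[
w_2=Z/2,\qquad w_3=\cdots=w_{K+1}=(Z-1)/2,\qquad w_{K+2}=-1/2 .
\]
As $w_{K+2}+t_{K+2}=0$, the second component ends at $O(\eta^3)$. The first ends at
\[
\Psi-\eta^2B^*\sum_kt_k(w_k+t_k/2)B\Psi+O(\eta^3)=\Psi-\tfrac{K-1}2\eta^2B^*ZB\Psi+O(\eta^3)=(1+hsG)\Psi+O(\eta^3).
\]
We finish by measuring which summand we are in, and resetting to a fixed state of $\mathcal V$ if it is the second. Since $G^*=-G$, this gives the stated map. The charge is
\[
\eta^2\sum_{k\ge2}\|w_kB\Psi\|^2+O(\eta^3)=\eta^2\bigl(\tfrac14+\tfrac{K-1}2+\tfrac14\bigr)\|B\Psi\|^2+O(\eta^3),
\]
as required. Mixed states follow by linearity.
\end{proof}

\section{Mean field}\label{Mean}

Here we prove Theorem~\ref{Tscheme}. Each element will carry a register whose state describes its value, at first vaguely and in the end to within about $1/m$. The registers are sharpened by a long sequence of weak comparisons, each with a new partner. We arrange that the \emph{average} effect of a partner is the motion we want, and that this is so for both members of a pair, who can then share the charge. The averaging is of the kind familiar from the Hartree limit for interacting particles (e.g.\ \cite{Spohn}), and from density matrix exponentiation \cite{LMR}.

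As in \cite{FGGS}, we move the problem to a circle. Toss fair bits $\beta_i$ and let $\theta_i=\pi(X_i+\beta_i)$. The $\theta_i$ are independent and uniform in $\R/2\pi\Z$, and
\[
\sgn\sin(\theta_i-\theta_j)=(-1)^{\beta_i+\beta_j}\sgn(X_i-X_j)
\]
is available from one comparison. Likewise $\sgn\sin(\theta_i-\vp)$, for a known $\vp$, is available from one threshold query. We ignore null sets of angles.

\mn
\textbf{States.}
Let $\xi_j=\binom{2j}j4^{-j}$, the sequence used by Childs and Lee \cite{CL} to solve the adversary program for ordered search. It is decreasing, with $\xi_j\le(\pi j)^{-1/2}$ for $j\ge1$. For $0\le p<2m$ put
\[
a_p=\xi_{\lfloor p/2\rfloor},\qquad b_p=\sum_{j\ge m}\frac{\xi_j}{2j+1-2\lceil p/2\rceil},\qquad\mu_p=\frac2\pi a_pb_p .
\]
Unless otherwise indicated, $p$ and $q$ range over $\{0,\ldots,2m-1\}$. We have
\begin{equation}\label{suma}
\sum_pa_p^2\le\frac2\pi\ln m+O(1).
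\end{equation}
The sequence $(a_p)$ is nonincreasing, $(b_p)$ is positive and nondecreasing, and
\begin{equation}\label{abbounds}
a_p=O((p+1)^{-1/2}),\qquad b_p\le\sum_{j\ge m}(2j-p)^{-3/2}=O((2m-p)^{-1/2}).
\end{equation}

\begin{lemma}\label{Lmu}
The $\mu_p$ sum to $1$, and for each $p$,
\begin{equation}\label{flow}
\frac2\pi\sum_{q:\,p-q\ \mathrm{odd}}\frac{a_pa_q}{p-q}=\mu_p-\mathbf 1_{\{p=0\}}.
\end{equation}
\end{lemma}

\begin{proof}
For $\zeta>0$,
\[
\sum_{j\ge0}\frac{\xi_j}{j+\zeta}=\int_0^1t^{\zeta-1}(1-t)^{-1/2}dt=\frac{\Gamma(\zeta)\Gamma(1/2)}{\Gamma(\zeta+1/2)}.
\]
The outer expressions are meromorphic on $\CC$, so they agree at $\zeta=1/2-k$ for integers $k\ge0$. This gives $\sum_{j\ge0}\xi_j/(2j+1-2k)=\frac\pi2\mathbf 1_{\{k=0\}}$. Taking $k=\lceil p/2\rceil$, we get
\[
\sum_{q:\,p-q\ \mathrm{odd}}\frac{a_q}{p-q}=-\sum_{j<m}\frac{\xi_j}{2j+1-2k}=b_p-\frac\pi2\mathbf 1_{\{p=0\}},
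\]
which is \eqref{flow}, since $a_0=1$. The left sides of \eqref{flow} sum to zero by antisymmetry, so $\sum\mu_p=1$.
\end{proof}

The register of an element is a space $\h$ with orthonormal basis $e_p,e_p'$ ($0\le p<2m$). Write $e_p(\vp)=(\cos\vp)e_p+(\sin\vp)e_p'$. The intended state of an element of angle $\theta$ at time $t\in(0,1]$ is the unit vector
\[
\psi_\theta(t)=\sum_p\sqrt{\nu_p(t)}\,e_p(p\theta),\qquad\text{where }\ \nu_p(t)=(1-t)\mathbf 1_{\{p=0\}}+t\mu_p>0 .
\]
Equivalently,
\begin{equation}\label{modes}
\psi_\theta(t)=\sum_{|p|<2m}e^{\ii p\theta}v_p(t),
\end{equation}
where the vectors $v_0=\sqrt{\nu_0}\,e_0$ and $v_{\pm p}=\sqrt{\nu_p}\,(e_p\mp\ii e_p')/2$ ($p>0$) are mutually orthogonal.

\mn
\textbf{Start and finish.}
The next two lemmas say that an early state is cheap to prepare, to any accuracy, and that the last state reveals $\theta$.

\begin{lemma}\label{Lstart}
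There is a $\tau=\tau(m)\in(0,1)$ such that for every $\zeta>0$ some scheme of charge at most $20$, on one element, produces a state within $\zeta$ of $\psi_\theta(\tau)$, whatever the angle $\theta$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator of the arc $(0,\pi-1)=\{u:\sin u>0,\ \sin(u+1)>0\}$, and let $\chi_p$ ($p\in\Z$) be its Fourier coefficients. They are all nonzero, since $\pi$ is irrational, and $\chi_0>1/3$. Choose $\tau$ with $\sqrt\tau\le\min_{|p|<2m}|\chi_p|$.

For a large $R$, prepare the uniform superposition of $R$ equally spaced angles $\vp$. Compute the signs of $\sin(\theta-\vp)$ and $\sin(\theta-\vp+1)$ with two threshold queries, and measure whether both are positive. If so, the unnormalized state is $R^{-1/2}\sum_\vp\chi(\theta-\vp)|\vp\rangle$. For $|p|<2m$, its coefficient on the unit vector $u_p=R^{-1/2}\sum_\vp e^{-\ii p\vp}|\vp\rangle$ is a Riemann sum, which tends to $\chi_pe^{\ii p\theta}$ as $R\to\infty$, uniformly in $\theta$.

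Consider the linear map that sends $u_p$ to $v_p(\tau)/(3\chi_p)$ for $|p|<2m$ and kills the orthogonal complement of these $u_p$. It is a contraction, since $\|v_0(\tau)\|\le1$ and $\|v_p(\tau)\|\le\sqrt\tau$ for $p\ne0$. So it can be realized as one outcome of a measurement. If both measurements succeed, then by \eqref{modes} the unnormalized state is $\psi_\theta(\tau)/3+o(1)$. For large $R$, then, an attempt succeeds with probability at least $1/10$, and yields a state within $\zeta/2$ of the target. Repeat until success, giving up after a sufficiently large fixed number of attempts. The charge is at most $2\sum_{k\ge0}(9/10)^k=20$.
\end{proof}

\begin{lemma}\label{Lfinish}
There is a measurement on $\h$ whose outcome $\vp\in\R/2\pi\Z$ on the state $\psi_\theta(1)$ satisfies $\E\ln(1+m\,\mathrm{dist}(\theta,\vp))=O(1)$ for every $\theta$.
\end{lemma}

\begin{proof}
Let $R=4m-1$ and $v_p=v_p(1)$. Use the orthonormal vectors $R^{-1/2}\sum_{|p|<2m}e^{\ii p\vp}v_p/\|v_p\|$, for $\vp$ a multiple of $2\pi/R$, and complete the measurement arbitrarily. The outcome $\vp$ has probability $|A(\theta-\vp)|^2/R$, where $A(u)=\sum_{|p|<2m}\|v_p\|e^{\ii pu}$.

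Suppose $1/m\le|u|\le\pi$, and let $k=\lceil1/|u|\rceil\le m$. By \eqref{abbounds}, the terms of $A(u)$ with $|p|<k$ or $|p|>2m-k$ contribute $O(m^{-1/4}k^{3/4})$. On each of the ranges $k\le p\le m$ and $m<p\le2m-k$, the sequence $\|v_{\pm p}\|=\sqrt{a_pb_p/\pi}$ is a product of two monotone sequences whose maxima have product $O((km)^{-1/4})$. Summation by parts bounds the contribution of these ranges by $O((km)^{-1/4}/|u|)$. So an outcome at distance $u\ge1/m$ from $\theta$ has probability $O((mu)^{-3/2})$, and the expectation in question is $O(1+\sum_{j\ge1}j^{-3/2}\ln(1+j))=O(1)$.
\end{proof}

\nin
\textbf{Interaction.}
For $t\in[\tau,1]$ define vectors in $\h\otimes\h$ by
\[
\Omega=\sum_p\frac{a_p}{\nu_p(t)}(e_p\otimes e_p+e_p'\otimes e_p'),\qquad
\Omega'=\sum_p\frac{a_p}{\nu_p(t)}(e_p'\otimes e_p-e_p\otimes e_p').
\]
Let $B_t\Psi=(\langle\Omega,\Psi\rangle,\langle\Omega',\Psi\rangle)$ and $G_t=B_t^*JB_t$, so that $G_t\Psi=\langle\Omega,\Psi\rangle\Omega'-\langle\Omega',\Psi\rangle\Omega$. Write $\sigma_\theta(t)$ for the density matrix of $\psi_\theta(t)$, and $\tr_1,\tr_2$ for the partial traces over the first and second factors. The following computation is the main point of the algorithm.

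\begin{lemma}\label{Lmean}
With $s=\sgn\sin(\theta-\theta')$, all states taken at time $t$, and expectations over the indicated uniform angle:

\nin
{\rm (a)} $\E_{\theta'}\tr\bigl(B_t^*B_t(\sigma_\theta\otimes\sigma_{\theta'})\bigr)=\sum_pa_p^2$;

\nin
{\rm (b)} $\E_{\theta'}\,s\tr_2[G_t,\sigma_\theta\otimes\sigma_{\theta'}]=2\,\partial_t\sigma_\theta$;

\nin
{\rm (c)} $\E_{\theta}\,s\tr_1[G_t,\sigma_\theta\otimes\sigma_{\theta'}]=2\,\partial_t\sigma_{\theta'}$.
\end{lemma}

\begin{proof}
Let $u=\theta-\theta'$. Then
\[
B_t(\psi_\theta\otimes\psi_{\theta'})=\sum_qa_q(\cos qu,\sin qu),
\]
which gives (a).

Since $G_t^*=-G_t$, we have $\tr_2[G_t,\sigma_\theta\otimes\sigma_{\theta'}]=|V\rangle\langle\psi_\theta|+|\psi_\theta\rangle\langle V|$, where $V\in\h$ is obtained from $G_t(\psi_\theta\otimes\psi_{\theta'})$ by taking the inner product with $\psi_{\theta'}$ in the second factor. This operation sends $\Omega$ to $\sum_pa_p\nu_p^{-1/2}e_p(p\theta')$ and $\Omega'$ to $\sum_pa_p\nu_p^{-1/2}e_p(p\theta'+\frac\pi2)$. Hence
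\begin{align*}
V&=\sum_{p,q}\frac{a_pa_q}{\sqrt{\nu_p}}\,e_p\bigl(p\theta'+qu+\tfrac\pi2\bigr)\\
&=\sum_{p,q}\frac{a_pa_q}{\sqrt{\nu_p}}\Bigl[\cos((p-q)u)\,e_p\bigl(p\theta+\tfrac\pi2\bigr)+\sin((p-q)u)\,e_p(p\theta)\Bigr].
\end{align*}
For integer $k$ we have $\E\,s\cos ku=0$, while $\E\,s\sin ku$ is $2/(\pi k)$ if $k$ is odd and $0$ if $k$ is even. So by \eqref{flow},
\[
\E_{\theta'}\,sV=\sum_p\frac{\mu_p-\mathbf 1_{\{p=0\}}}{\sqrt{\nu_p}}\,e_p(p\theta)=2\,\partial_t\psi_\theta,
\]
which gives (b). Finally, exchanging the two factors fixes $\Omega$ and negates $\Omega'$, so negates $G_t$; and exchanging $\theta$ and $\theta'$ negates $s$. So (c) follows from (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tscheme}]
We use a large integer $\ell$ and a small $\zeta>0$, both chosen in terms of $m$. Let $L=2^\ell$, $h=(1-\tau)/(2\ell)$ and $t_k=\tau+2hk$, so that $t_\ell=1$. Index the elements by $\{0,1\}^\ell$.

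First prepare each register by Lemma~\ref{Lstart}. Then, in round $k=1,\ldots,\ell$, pair the elements whose indices differ only in coordinate $k$. To the registers of each pair $(i,j)$ apply Lemma~\ref{Lweak} with this $h$, with $B=B_{t_{k-1}}$, $K=m$, and $s=\sgn\sin(\theta_i-\theta_j)$. Finally measure each register as in Lemma~\ref{Lfinish}, with outcome $\vp_i$, and let $Y_i\in[0,1]$ minimize $\mathrm{dist}(\pi(Y_i+\beta_i),\vp_i)$. By the triangle inequality, $\pi|X_i-Y_i|\le2\,\mathrm{dist}(\theta_i,\vp_i)$.

For the analysis, note that $\|B_t\|$ and $\|\partial_t^2\sigma_\theta(t)\|$ are $O_m(1)$ on $[\tau,1]$, because the $\nu_p$ are bounded away from zero there. Let $\rho_{i,k}(\theta)$ be the reduced state of register $i$ after $k$ rounds, given $\theta_i=\theta$ and averaged over the other angles, and let
\[
\zeta_k=\max_i\sup_\theta\|\rho_{i,k}(\theta)-\sigma_\theta(t_k)\|_1 .
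\]
Thus $\zeta_0\le\zeta$.

Before round $k$, all interactions have taken place within the subcubes obtained by fixing coordinates $k,\ldots,\ell$. Partners $i,j$ in round $k$ lie in different subcubes, and the angles are independent. So their averaged joint state, given $\theta_i=\theta$ and $\theta_j=\theta'$, is exactly $\rho_{i,k-1}(\theta)\otimes\rho_{j,k-1}(\theta')$. With $G=G_{t_{k-1}}$, Lemma~\ref{Lweak} now gives
\[
\rho_{i,k}(\theta)=\rho_{i,k-1}(\theta)+h\,\E_{\theta'}\,s\tr_2[G,\rho_{i,k-1}(\theta)\otimes\rho_{j,k-1}(\theta')]+O_m(h^{3/2}),
\]
while Lemma~\ref{Lmean}(b) gives
\[
\sigma_\theta(t_k)=\sigma_\theta(t_{k-1})+h\,\E_{\theta'}\,s\tr_2[G,\sigma_\theta(t_{k-1})\otimes\sigma_{\theta'}(t_{k-1})]+O_m(h^2).
\]
The corresponding statements for $j$ hold by Lemma~\ref{Lmean}(c). Subtracting, we find
\[
\zeta_k\le(1+O_m(h))\zeta_{k-1}+O_m(h^{3/2}),
\]
and since $\ell h\le1/2$ this implies $\zeta_k=O_m(\zeta+\sqrt h)$ for all $k\le\ell$.

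It follows from Lemmas~\ref{Lweak} and \ref{Lmean}(a) that the expected charge of one pair in one round is
\[
h\Bigl(\frac m{m-1}\sum_pa_p^2+O_m(\zeta+\sqrt h)\Bigr).
\]
There are $\ell$ rounds of $L/2$ pairs. So by \eqref{suma} the total expected charge is at most
\[
20L+\frac L4\Bigl(\frac2\pi\ln m+O(1)+O_m(\zeta+\sqrt h)\Bigr).
\]
By Lemma~\ref{Lfinish}, also $\E\ln(1+m|X_i-Y_i|)\le O(1)+\zeta_\ell\ln(1+m)$. Taking $\zeta$ small enough and $\ell$ large enough completes the proof.
\end{proof}

\section{Sorting}\label{Sorting}

Here we derive Theorem~\ref{Tsharp}(a) from Theorem~\ref{Tscheme}. All algorithms in this section are always correct. We say that one has \emph{cost $A$ and excess $A'$} if on every input its number $T$ of comparisons satisfies $\E(T-A)^+\le A'$. Costs and excesses add when algorithms are run in succession.

\begin{lemma}\label{Lsplit}
For each $m\ge2$ there is an $N_m$ such that any $N\ge N_m$ elements can be split into $m$ consecutive groups, of sizes $\lfloor N/m\rfloor$ or $\lceil N/m\rceil$, with cost $N\ln m/(2\pi)$ and excess $O(N)$.
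\end{lemma}

\nin
The idea is that when many independent copies of a scheme run in parallel, the number of queries wanted at each step is concentrated, so that charge can be exchanged for actual comparisons.

\begin{proof}
Here $o(\cdot)$ refers to $N\to\infty$ with $m$ fixed. After relabeling the elements at random, we may suppose for the analysis that their order is that of independent uniform values $X_1,\ldots,X_N\in[0,1]$. The procedure below never makes more than $O_m(N)$ comparisons, so events of probability $o(1)$ contribute $o(N)$ to the excess.

Sort the first $\lceil\sqrt N\rceil$ elements (the \emph{sample}) classically, with $o(N)$ comparisons. The \emph{proxy} of $a\in[0,1]$ is the sample element whose rank in the sample is nearest to $a\sqrt N$. With probability $1-o(1)$ every $a$ is within $N^{-1/5}$ of the value of its proxy. Condition on sample values for which this holds.

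Divide the other elements into $S\le N/L$ blocks of size $L$, with fewer than $L$ left over. Consider running the scheme of Theorem~\ref{Tscheme} on all blocks in parallel, with measurements deferred, and with each threshold query replaced by a comparison with the corresponding proxy. There are finitely many thresholds, so for a given block the replacement changes no answer with probability $1-o(1)$.

Suppose the scheme has $k$ optional queries, of expected charges $\lambda_1,\ldots,\lambda_k$. The blocks are independent. So if we measured the controls of the $j$th query in all blocks, the number of $1$'s would, over the random input, be binomial with parameters $S$ and $\lambda_j+o(1)$. It would therefore exceed $T_j:=\lceil S(\lambda_j+1/k)\rceil$ with probability $o(1)$.

What we actually do at this step is to perform, coherently for $i=1,\ldots,T_j$, the query of the $i$th block whose control is $1$, if there is one. This takes $T_j$ comparisons, and agrees with the intended step on the subspace where at most $T_j$ controls are $1$. On a given input, the actual and intended final states thus differ in norm by at most twice the sum of the square roots of the $k$ overflow probabilities in the intended run. By Jensen's Inequality this has expectation $o(1)$. Put $Y_i=0$ for the $o(N)$ elements outside the blocks. We have now used
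\[
\sum_jT_j+o(N)\le N\ln m/(2\pi)+O(N)
\]
comparisons, and have estimates with $\sum_i\E\ln(1+m|X_i-Y_i|)=O(N)$.

The rest is classical. The proxies of $1/m,\ldots,(m-1)/m$ define $m$ buckets. Find the bucket of each element by a doubling search starting from the bucket suggested by $Y_i$. This takes $O(1+\ln(1+m|X_i-Y_i|))$ comparisons for element $i$, so $O(N)$ in all in expectation. With probability $1-o(1)$ every bucket has at most $2N/m$ elements. Each of the $m-1$ required cuts is now at a known rank in a known bucket, and can be made by linear-time selection \cite{BFPRT} with $O(N/m)$ comparisons.
\end{proof}

\begin{cor}\label{Csort}
For every $\delta>0$ and $N$, we can sort $N$ elements with cost $N\ln N/(2\pi)$ and excess $\delta N\ln N+O_\delta(N)$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{Lsplit} recursively, and sort groups of fewer than $N_m$ elements classically. We may assume $N_m>m+1$, so there are at most $\ln N/\ln m$ levels of splitting. The cost is at most $N\ln N/(2\pi)$ and the excess is $O(N\ln N/\ln m)+O(N\ln N_m)$. Take $m$ large in terms of $\delta$.
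\end{proof}

To pass to general $P$ we use a greedy chain decomposition, as in \cite{CFJJM}, together with the following special case of a result of Frederickson and Johnson \cite{FJ}.

\begin{thm}\label{TFJ}
The $r$ smallest elements in a union of at most $r$ sorted lists can be found with $O(r)$ classical comparisons.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{Tsharp}(a)]
Partition $P$ into chains by repeatedly removing a longest chain. For $j\ge0$ let $P_j$ be the union of those chains whose sizes lie in $(2^{-j-1}n,2^{-j}n]$, let $r_j$ be their number, and let $n_j=|P_j|$. We ignore those $j$ with $n_j=0$. Then $r_j\le2^{j+1}n_j/n$, and by the greedy choice no chain in $P_j$ has more than $2^{-j}n$ elements.

So if $w_j>0$ and $\sum w_j\le1$, then the vector equal to $w_j2^j/n$ on each $P_j$ belongs to $\cee(P)$, and so does the box between it and the origin. By \eqref{vol} and $n!\ge(n/e)^n$,
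\[
\sum_jn_j\ln(w_j2^j)\le\ln e(P)+n .
\]
Taking first $w_j=n_j/n$ and then $w_j=2^{-j/2}/4$, we get
\begin{equation}\label{chains}
\sum_jn_j\ln r_j\le\ln e(P)+2n\qquad\text{and}\qquad\sum_jjn_j=O(\ln e(P)+n).
\end{equation}

To sort $P_j$, repeatedly extract its $r_j$ smallest remaining elements by Theorem~\ref{TFJ} (the last batch may be smaller), and sort each batch by Corollary~\ref{Csort}. This has cost $n_j\ln r_j/(2\pi)$ and excess $\delta n_j\ln r_j+O_\delta(n_j)$. Then merge the sorted $P_j$ classically, along a binary tree in which $P_j$ has depth $O(\ln(j+2))$; such a tree exists by Kraft's Inequality. The number of comparisons used in merging is
\[
O\Bigl(\sum_jn_j\ln(j+2)\Bigr)\le\delta\sum_jjn_j+O_\delta(n).
\]
By \eqref{chains}, the whole algorithm has cost $\ln e(P)/(2\pi)$ and excess $O(\delta)\ln e(P)+O_\delta(n)$. Rescaling $\delta$ gives the theorem.
\end{proof}

\section{Problems}\label{Problems}

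Our algorithm never errs, but its number of comparisons is random, so Corollary~\ref{Casymp} does not cover $\eps=0$. There the constant for $A_n$ is still only known to lie between $1/(2\pi)$ and $1/\pi$.

\begin{question}
Is $Q_0(A_n)\sim n\ln n/(2\pi)$?
\end{question}

We have made no attempt to control $N_m$, and our bounds on lower order terms are correspondingly poor. The natural analogue of Fredman's theorem would be a positive answer to the first part of the next question. The second part asks whether the dependence on $\eps$ in Theorem~\ref{TYao} disappears in the limit even when $\ln e(P)=O(n)$.

\begin{question}
Fix $\eps\in(0,1)$. Is $Q_\eps(P)\le\ln e(P)/(2\pi)+O_\eps(n)$? Is $Q_\eps(P)\ge(1-o(1))\ln e(P)/(2\pi)$ whenever $e(P)\to\infty$?
\end{question}

Finally, the inequality $\ln e(P)\le\Lambda(P)$ is asymptotically tight for large antichains, but we do not know the best constant in the other direction. The following would be tight for $A_2$.

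\begin{question}
Is $\Lambda(P)\le\log_2e(P)$ for every $P$?
\end{question}

\end{document}
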